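\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newcommand{\BPG}{BP^{(\!(G)\!)}}
\newcommand{\MUG}{MU^{(\!(G)\!)}}
\newcommand{\BPC}{BP^{(\!(C_4)\!)}}
\newcommand{\BPR}{BP_{\mathbb R}}
\newcommand{\tn}[1]{\langle #1\rangle}
\newcommand{\F}{\mathbb F_2}
\newcommand{\HZ}{H\underline{\mathbb Z}}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\Oz}{\Omega^\infty_0}
\DeclareMathOperator{\SliceSS}{SliceSS}
\DeclareMathOperator{\Tor}{Tor}

\title[Slice spectral sequences beyond height 4]{The Slice Spectral Sequences of $C_4$-Equivariant Theories beyond Height 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

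\begin{abstract}
We prove that the slice spectral sequence of $BP^{(\!(C_4)\!)}\langle2\rangle$, computed by Hill--Shi--Wang--Xu, is a direct summand of the slice spectral sequence at every larger even height, and that the same holds for the homotopy fixed point spectral sequence of $E_4^{hC_4}$. We extend their computation to a complete one for a $C_4$-theory of each height $h\ge4$. The splittings exist for all cyclic $2$-groups and all heights, which proves a conjecture of Meier--Shi--Zeng.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The homotopy fixed points $E_h^{hG}$ of Lubin--Tate theories under finite groups approximate the $K(h)$-local sphere. At the prime $2$, for a cyclic $2$-group $G$ of order $2q$, they are studied through the connective models $\BPG\tn m$ of height $h=qm$. The slice spectral sequences of these models are completely known for $G=C_2$ \cite{HK}, and otherwise only for $\BPC\tn1$ \cite{HHR2} and $\BPC\tn2$. The last case is the main theorem of Hill, Shi, Wang, and Xu \cite[Theorem 1.2]{HSWX}. Its differentials have lengths up to $61$, and many of them are found by arguments special to height $4$.

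We show that this entire computation recurs at all larger heights, and we extend it. The theories in our statements are $2$-completed, and $\BPG\tn\infty$ means $\BPG$. We write $\SliceSS$ for the integer-graded slice spectral sequence.

\begin{thm}\label{thm:split}
Let $G$ be a nontrivial cyclic $2$-group and let $1\le m<m'\le\infty$. For $k\le 2^{m+1}-2$, the quotient map
\[\Omega^\infty\Sigma^{k\rho_G}\BPG\tn{m'}\longrightarrow\Omega^\infty\Sigma^{k\rho_G}\BPG\tn m\]
has a $G$-equivariant homotopy section. The map
\[\SliceSS(\BPG\tn{m'})\longrightarrow\SliceSS(\BPG\tn m)\]
is a split surjection of spectral sequences of Mackey functors.
\end{thm}

For $G=C_4$ we also determine new summands. Let $\bar t_i$ be the generator called $\bar r_{2^i-1}$ in \cite{HSWX}. For $a\ge b\ge1$, consider the quotient by a monomial ideal
\[Z(a,b)=\BPC\tn a/(\bar t_i\cdot\gamma\bar t_j: i,j>b).\]
It has height $a+b$, in the sense that $\pi^e_*Z(a,b)/(2,v_1,\dots,v_j)$ is finite exactly when $j\ge a+b$. For instance, $Z(2,2)=\BPC\tn2$, and $Z(3,2)=\BPC\tn3/N(\bar t_3)$ has height $5$.

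\begin{thm}\label{thm:compute}
Define integers $p_{i,l}$ by
\[\sum_l p_{i,l}z^l=z^{2^i-1}\prod_{j=1}^b\frac{1-z^{2^{i+j}-1}}{1-z^{2^j-1}}.\]
The $C_4$-slice spectral sequence of $Z(a,b)$ is isomorphic to
\[C_4\text{-}\SliceSS(\BPC\tn b)\ \oplus\bigoplus_{b<i\le a}\ \bigoplus_l\ C_2\text{-}\SliceSS\big(\Sigma^{l\rho_2}\BPR\tn{i+b}\big)^{\oplus p_{i,l}}.\]
Taking $b=2$, this and \cite{HSWX,HK} give all differentials for the height-$h$ theory $Z(h-2,2)$, for every $h\ge4$. With $r=\max(61,2^{h+1}-1)$, there are no differentials longer than $d_r$, and there is a horizontal vanishing line of filtration $r$. This spectral sequence is a direct summand of $\SliceSS(\BPC\tn m)$ for all $m\ge h-2$.
\end{thm}

Our last theorem concerns the Lubin--Tate theories themselves. We write $E_{qm}$ for the $G$-equivariant model of \cite{BHSZ}, over any finite residue field of characteristic $2$. These models include the theory $E_4$ of \cite[Theorem 1.1]{HSWX}. Let $\Oz M=\Omega^\infty\tau_{\ge1}M$.

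\begin{thm}\label{thm:LT}
Let $G$ be a cyclic $2$-group of order $2q$ and let $1\le m<m'<\infty$. Both $\Oz\BPG\tn m$ and $\Oz E_{qm}$ are $G$-equivariant homotopy retracts of $\Oz E_{qm'}$. Consequently:
\begin{enumerate}
\item in positive stems, $\SliceSS(\BPG\tn m)$ is a direct summand of $\SliceSS(E_{qm'})$;
\item for each representation $V$, the homotopy fixed point spectral sequence of $E_{qm}$ in the stems $V+j$, $j\ge1$, is a direct summand of that of $E_{qm'}$;
\item for every $V\in RO(G)$, the group $\pi_V^GE_{qm}$ is a direct summand of $\pi_V^GE_{qm'}$.
\end{enumerate}
\end{thm}

Since these theories are $\rho_G$-periodic, part (2) accounts for every differential. Thus all differentials and all homotopy groups of $E_4^{hC_4}$ occur in $E_h^{hC_4}$ for every even $h\ge6$.

\subsection{Motivation and earlier work}
Several features of the height-$4$ computation have been generalized. These are the Lubin--Tate models \cite{BHSZ}, the vanishing line for the periodic theories \cite{DLS}, the periodicities \cite{DHL}, and the differentials above the line of slope $1$ \cite{MSZ}. Wu \cite{Wu} extended some of the $d_{11}$, $d_{19}$ and $d_{43}$-differentials to families at all heights.

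The source of Theorem~\ref{thm:split} is the observation in \cite[Section 6]{HSWX} that the differentials of $\BPC\tn1$ reappear for $\BPC\tn2$. Meier, Shi, and Zeng \cite[Conjecture 1.4]{MSZ} conjectured that $\SliceSS(\BPG\tn{m+1})\to\SliceSS(\BPG\tn m)$ is always surjective on all pages and on all differentials. Theorem~\ref{thm:split} proves this. Completion is harmless here, since it tensors finitely generated groups with $\mathbb Z_2$. Some restriction on the grading is necessary, as the class $u_{2\sigma}^2$ for $\BPR\tn1$ shows. The successive kernels give the classification of differentials by height asked for in \cite[Conjecture 1.3]{MSZ}.

Our method is unstable, and it is modeled on Wilson's splitting theorem for $BP$ \cite{Wi}. For $G=C_2$, unstable splittings were studied by Kitchloo--Wilson \cite{KW}. Hill--Hopkins \cite{HH} computed the equivariant homology of the spaces $\Omega^\infty\Sigma^{k\rho_2}MU_{\mathbb R}$ and announced an analogue for larger cyclic groups. We do not use these results. Instead we compute the $G$-action on underlying homology, starting from the Ravenel--Wilson Hopf ring \cite{RW}. Carrick's cofreeness theorem \cite{Ca} then converts this information into genuine equivariant maps.

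We do not compute the whole spectral sequence of $\BPC\tn m$ for $m\ge3$. The proof of Theorem~\ref{thm:compute} shows that it is the direct sum of the spectral sequence of $Z(m,m-1)$ and that of the multiples of $N(\bar t_m)$. So the following is what remains open.

\begin{quest}
What are the differentials in $\SliceSS(\Sigma^{(2^m-1)\rho_4}\BPC\tn m)$ for $m\ge3$?
\end{quest}

\subsection{Summary of the contents}
Section~\ref{sec:prelim} collects background and explains how unstable maps act on spectral sequences. Section~\ref{sec:fgl} contains the algebra. In Section~\ref{sec:homology} we compute the homology of the relevant infinite loop spaces and construct equivariant maps between them. Section~\ref{sec:slice} proves Theorems~\ref{thm:split} and~\ref{thm:compute}, and Section~\ref{sec:LT} proves Theorem~\ref{thm:LT}.

\section{Preliminaries}\label{sec:prelim}

From now on $G$ is a cyclic $2$-group of order $2q$ with generator $\gamma$. The letters $H$ and $K$ denote \emph{nontrivial} subgroups. Homology has coefficients in $\F$.

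\subsection{Norms of Real bordism}
Let $B=\BPG$, before completion. By \cite[Section 5]{HHR} and \cite[Section 1]{BHSZ},
\[\pi_*^eB=\mathbb Z_{(2)}[\gamma^at_i: 0\le a<q,\ i\ge1],\qquad \psi(x)=x+_{\gamma F}\sum_{i\ge1}{}^{\gamma F}\,t_ix^{2^i}.\]
Here $F$ is the formal group law of the orientation $x$ coming from the first smash factor, and $\psi\colon F\to\gamma F$ is the strict isomorphism with $\gamma x=\psi(x)$. The class $t_i$ lifts to $\bar t_i\in\pi^{C_2}_{(2^i-1)\rho_2}B$.

Put $S=\pi_*^eB/2$. We use \emph{degree} for half of the topological dimension, so that $\deg t_i=2^i-1$. The subgroup $C_2$ acts trivially on $S$, and over $S$ we have $\gamma^{q-1}\psi\circ\dots\circ\psi=[-1]_F$.

The spectrum $B$ is a retract of the commutative $G$-ring $\MUG_{(2)}$ by homotopy ring maps. It therefore has maps $N_K^Hi_K^*B\to i_H^*B$ which multiply conjugates on the underlying level. Carrick \cite[Theorem 1.1]{Ca} proved that $\MUG$ is \emph{cofree}, meaning that $\MUG\to F(EG_+,\MUG)$ is an equivalence. Hence $B^\wedge_2$ is cofree.

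Let $J$ be an invariant monomial ideal of $A=S^0[G\cdot\bar t_1,G\cdot\bar t_2,\dots]$. By the Reduction Theorem and the argument of \cite[Section 6]{HHR}, the $\MUG$-module $B\wedge_AA/J$ has slice associated graded $\HZ\wedge A/J$. This construction defines $\BPG\tn m$ and $Z(a,b)$.

By a \emph{$B$-module} we mean a module in the homotopy category of $G$-spectra whose underlying $BP$-action refines to a module structure over the $E_1$-ring $BP$. Chadwick--Mandell \cite{CM} show that $BP\to MU_{(2)}$ is an $E_2$-map, and that every homotopy ring map from $MU$ to an even $E_2$-ring lifts to an $E_2$-map. So the quotients above and the theories $E_{qm}$ are $B$-modules.

\subsection{Permutation modules}
Consider $\F[G]$-modules $A$ on which $C_2$ acts trivially. The \emph{Brauer quotient} is
\[A(H)=A^H/tr_{H'}^HA^{H'},\qquad [H:H']=2.\]
In particular $A(C_2)=A$. If $A$ is a permutation module, the $H$-fixed basis elements form a basis of $A(H)$. On permutation modules, therefore, $A\mapsto A(H)$ commutes with tensor products and duals.

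Suppose that $A$ is a commutative $G$-algebra, and put $A_H=A/(hy-y: h\in H,\ y\in A)$. The norm $N(y)=\prod_{h\in H/C_2}hy$ is additive modulo transfers, so it defines a ring map $N\colon A_H\to A(H)$. This map is an isomorphism if $A$ is a polynomial or Laurent polynomial algebra on variables permuted freely by $G/C_2$.

The next lemma is a version of a result of Bouc \cite{Bo}.

\begin{lem}\label{lem:perm}
\hfill
\begin{enumerate}
\item A map of permutation modules that is injective on all Brauer quotients is split injective, and its cokernel is a permutation module.
\item Let $C_l\to\dots\to C_0$ be a complex of permutation modules such that each $C_\bullet(H)$ is exact in positive degrees. Then $H_0(C_\bullet)$ is a permutation module, with Brauer quotients $H_0(C_\bullet(H))$.
\end{enumerate}
\end{lem}
\begin{proof}
Every module is a direct sum of cyclic modules $\F[\gamma]/(\gamma-1)^j$ with well-defined multiplicities. It is a permutation module exactly when only powers of two occur as $j$. So summands and duals of permutation modules are permutation modules.

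A map of permutation modules that is surjective on all Brauer quotients is surjective on all invariants, by induction on $H$. Hence it splits. If $f\colon A\to A'$ is as in (1), this applies to $f^*$, so $f^{**}$ is split injective. Since $A$ is a finite sum of modules $V_K\otimes\F[G/K]$ with $V_K$ trivial, $A\to A^{**}$ is split injective. Therefore $f$ is too. For (2), split off $C_l$ using (1) and induct on $l$.
\end{proof}

Let $Y$ be a $G$-spectrum with an equivariant graded map $\pi_*^eY\to A$. We say that $Y$ \emph{covers} $A$ if each $A(H)$ is spanned by the images of the groups $\pi^H_{k\rho_H}Y$, $k\in\mathbb Z$. In that case $A(H)$ vanishes in dimensions not divisible by $|H|$. Induction on $H$, using the transfer from $H'$, also gives:
\begin{equation}\label{eq:cover}
\text{every element of $A^H$ of dimension $k|H|$ comes from $\pi^H_{k\rho_H}Y$.}
\end{equation}

\subsection{Unstable maps and spectral sequences}
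We use the regular slice filtration. By Hill--Yarnall \cite{HY}, for $t\ge1$ a spectrum is slice $\ge t$ exactly when its geometric fixed points for every subgroup $L$ have no homotopy below dimension $t/|L|$. The same criterion holds with ordinary fixed points. In particular $P_1M=\tau_{\ge1}M$.

\begin{lem}\label{lem:unstable}
Let $f\colon\Oz M\to\Oz M'$ be a pointed $G$-map and let $V$ be a representation.
\begin{enumerate}
\item The map $f$ functorially induces maps of the slice and homotopy fixed point spectral sequences of $P_1M$ and $P_1M'$ in the stems $V+j$, $j\ge1$. They commute with restrictions, and with transfers if $V+j$ contains $\rho_G$.
\item Suppose that $M=M'$, and that each slice of $P_1M$ is a finite wedge of spectra $G_+\wedge_HS^{k\rho_H}\wedge\HZ^\wedge_2$. If $f$ is the identity on underlying homotopy groups, then it is a $G$-equivalence.
\end{enumerate}
\end{lem}
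\begin{proof}
We may assume that $M$ and $M'$ are slice $\ge1$. Put $X=\Omega^\infty M$ and $Y=\Omega^\infty P_{t+1}M$. Then $\Omega^\infty P^tM$ is the realization of the bar construction $X\times Y^\bullet$. The spectrum $\Sigma^\infty Y$ is slice $\ge t+1$ by the criterion above. So $\Sigma^\infty(X\times Y^s)$ is the wedge of $\Sigma^\infty X$ and a spectrum which is slice $\ge t+1$. It follows that pointed maps $X\to\Omega^\infty P^tM'$ extend over $\Omega^\infty P^tM$, uniquely up to contractible choice.

Thus $f$ induces a map of towers, and hence of the fibers $\Omega^\infty P^t_{t'}$. Their homotopy groups $\pi_{V+j}$ and boundary maps define the slice spectral sequence in the stated range. For the homotopy fixed point spectral sequence, use the underlying Postnikov tower instead. When $V+j$ contains $\rho_G$, transfers are induced by Pontryagin--Thom maps of $G$-spaces. This proves (1).

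For (2), the map induced on $\Omega^\infty P^t_tM$ is adjoint to a map $W\to P^t_tM$, where $W=\Sigma^\infty\Omega^\infty P_t^tM$ is slice $\ge t$. Its components are $H$-maps from the connective spectra $\Sigma^{-k\rho_H}W$ to $\HZ_2^\wedge$, with $k|H|=t$. Such maps are determined by their effect on underlying $\pi_0$, because the restrictions of $\underline{\mathbb Z}_2$ are injective. So $f$ induces the identity on each $\Omega^\infty P_t^tM$. It is then an equivalence on each $\Omega^\infty P^tM$, and hence on $X$.
\end{proof}

\section{Formal group law formulas}\label{sec:fgl}

Fix $H$, and put $d=[G:H]$ and $e=|H|/2$. We have $S_H=\F[\gamma^at_i:0\le a<d,\ i\ge1]$. For $\mathbf m=(m_0,\dots,m_{d-1})$, let
\[S_H\tn{\mathbf m}=S_H/(\gamma^at_i:i>m_a).\]
We write $S_H\tn m$ when all $m_a$ equal $m$.

\subsection{A regular sequence}
Over $S_H$, the series $\theta=\gamma^{d-1}\psi\circ\dots\circ\psi$ is an automorphism of $F$ with $\theta^e=[-1]_F$. Let $T_a(x)=x+\sum_i(\gamma^at_i)x^{2^i}$. Define $w_i$ and $c_i$, both of degree $2^i-1$, by
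\[\theta(x)=x+_F\sum_{i\ge1}{}^F\,w_ix^{2^i},\qquad \Theta(x):=T_{d-1}\circ\dots\circ T_0(x)=x+\sum_{i\ge1}c_ix^{2^i}.\]
Put $I_n=(w_1,\dots,w_n)$, with $I_0=0$. For $H=C_2$ this ideal is $(v_1,\dots,v_n)$, since both ideals express the condition $[2]_F(x)\equiv0\bmod x^{2^{n+1}}$. Parts (1) and (2) of the next lemma are variants of results in \cite{BHSZ,CH}.

\begin{lem}\label{lem:regular}
\hfill
\begin{enumerate}
\item The sequence $w_1,w_2,\dots$ is regular in $S_H$, and $I_n=(c_1,\dots,c_n)$.
\item Let $\ell=\sum m_a$. Then $w_1,\dots,w_\ell$ is regular in $S_H\tn{\mathbf m}$, with finite quotient. For $n\ge\ell$, the Koszul homology $H_*(w_1,\dots,w_n;S_H\tn{\mathbf m})$ lies in degrees at most
\[2^{n+1}-2-(n-\ell)-\sum_a(2^{m_a+1}-2).\]
\item If $n\le d(m-1)$, then $S_H\tn m/I_n$ is a domain.
\end{enumerate}
\end{lem}
\begin{proof}
Work modulo $I_n$ and modulo terms of order $2^{n+1}$. Then $\theta(x)=x$, so $[-1]_F(x)=x$. Thus the $2$-series of $F$ vanishes, as do those of the isomorphic laws $\gamma^aF$. These laws are $2$-typical, so they are additive to this order. Hence $\Theta=\theta$, which shows that $(c_1,\dots,c_n)\subset I_n$.

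At a geometric point of $S_H\tn{\mathbf m}$, the polynomial $\Theta$ has degree at most $2^\ell$. If $c_1,\dots,c_\ell$ vanish there, then $\Theta=x$, and so every $T_a=x$. Therefore $c_1,\dots,c_\ell$ and $w_1,\dots,w_\ell$ are homogeneous systems of parameters in a polynomial ring, and both are regular. The first $n$ terms of either sequence involve only $\gamma^at_i$ with $i\le n$, so both sequences are regular in $S_H$. Comparing Poincar\'e series gives the equality of ideals in (1).

The top degree of $S_H\tn{\mathbf m}/I_\ell$ is $\sum_{i\le\ell}(2^i-1)-\sum_a\sum_{i\le m_a}(2^i-1)$. The Koszul homology in (2) is that of $w_{\ell+1},\dots,w_n$ on this quotient. Adding their degrees gives the bound.

Part (3) is clear for $d=1$. For $d\ge2$ the ring is a complete intersection of dimension at least $2$. Take a geometric point of it other than the origin, and let $T_a$ have degree $2^{n_a}$ there. Since $\Theta\ne x$, we have $\sum n_a>n$. The derivative of $\Theta$ with respect to $\gamma^at_i$ is $(T_{a-1}\circ\dots\circ T_0)^{2^i}$. For $1\le i\le n_a$, these are additive polynomials without linear term, one of each degree $2^j$ with $1\le j\le\sum n_a$. So $dc_1,\dots,dc_n$ are independent at the point. The ring is thus smooth away from the origin, and normal by Serre's criterion. A normal connected graded ring is a domain.
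\end{proof}

\subsection{The rings $R_H$}
Give variables $\beta_0,\beta_1,\dots$ degree $-1$, and give $\beta_j$ \emph{weight} $2^j$. Elements of $S_H$ have weight $0$. The series $\beta(x)=\sum^F\beta_jx^{2^j}$ is the universal $2$-typical curve on $F$. Define
\[R_H=S_H[\beta_0,\beta_1,\dots]/\big(\theta(\beta(x))=\beta(x)\big).\]
The next proof adapts the allowable monomials of \cite{RW}. The degree bound is of the kind found in the unstable Landweber filtration of \cite{BJW}.

\begin{prop}\label{prop:filtration}
The ring $R_H$ has the same Poincar\'e series as $S_H[\beta_0]$. Each weight of $R_H$ has a finite filtration by $S_H$-modules whose quotients have the form $S_H/I_n$, on a generator of degree at most $-(2^{n+1}-2)$.
\end{prop}
\begin{proof}
Write $\theta(\beta(x))-_F\beta(x)=\sum^F_iw_i\beta(x)^{2^i}$ as $\sum^F_{s\ge1}r_sx^{2^s}$. The $r_s$ generate the defining ideal, and $r_s$ has the bidegree of $\beta_s$. The law $F$ is additive modulo the augmentation ideal $\mathfrak n$ of $S_H$. So we can write, homogeneously,
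\[r_s=\sum_{i\le s}C_{s,i}w_i,\qquad C_{s,i}\equiv\beta_{s-i}^{2^i}\bmod\mathfrak n.\]
Put $C_{s,i}=0$ for $i>s$.

Order the monomials in the $\beta_j$ first by their number of factors, and then lexicographically with $\beta_0>\beta_1>\cdots$. Given $k_1\le\dots\le k_n$, set $s_a=k_a+a$ and $\mu_0=\beta_{k_1}^2\beta_{k_2}^4\cdots\beta_{k_n}^{2^n}$. We claim that
\[\Delta:=\det(C_{s_a,i})_{a,i\le n}=\mu_0+(\text{an $S_H$-combination of larger monomials}).\]
Terms with a coefficient in $\mathfrak n$ have more factors, by homogeneity. For a nontrivial permutation $\pi$, the first $a$ with $\pi(a)\ne a$ contributes a subscript $s_a-\pi(a)<k_a$, so its term is lexicographically larger. This proves the claim.

Apply Cramer's rule to the relations $r_{s_1}=\dots=r_{s_n}=0$. For $l\le n$, it expresses $w_l\Delta$ as a combination of the $w_i$ with $i>n$. By homogeneity, every monomial in that expression has more factors than $\mu_0$. Therefore, in $R_H$,
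\begin{equation}\label{eq:lead}
I_n\mu_0\text{ lies in the $S_H$-span of the monomials larger than }\mu_0.
\end{equation}

From an arbitrary monomial $\mu$, remove successively factors $\beta_{k_1}^2,\beta_{k_2}^4,\dots$, each time with $k_i\ge k_{i-1}$ as small as possible. Let $n(\mu)$ be the number of factors removed when the process stops. Filter each weight of $R_H$ by the spans of the monomials $\ge\mu$. By \eqref{eq:lead}, the layer at $\mu$ is a quotient of $S_H/I_{n(\mu)}$. Its generator has degree at most $-(2^{n(\mu)+1}-2)$.

To count, let $\beta_j$ also stand for its bidegree $y^{2^j}z^{-1}$, and put $z_i=z^{2^i-1}$. Then $z_i\beta_k^{2^i}=\beta_{k+i}$. We claim that
\begin{equation}\label{eq:count}
\sum_\mu\mu\prod_{i\le n(\mu)}(1-z_i)=\frac1{1-\beta_0}.
\end{equation}
Let $\Phi(k,i)$ be the analogous sum over monomials in $\beta_k,\beta_{k+1},\dots$, where removal starts with the exponent $2^i$ and each exponent $2^l$ removed contributes $1-z_l$. Separating the monomials divisible by $\beta_k^{2^i}$ gives
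\[\Phi(k,i)=\frac{1-\beta_k^{2^i}}{1-\beta_k}\,\Phi(k+1,i)+(\beta_k^{2^i}-\beta_{k+i})\,\Phi(k,i+1).\]
Together with $\Phi(k,i)\equiv1\bmod y^{2^k}$, this determines $\Phi$, by induction on weight and descending induction on $k$. The product $\prod_{l=k}^{k+i-1}(1-\beta_l)^{-1}$ satisfies both conditions. Taking $(k,i)=(0,1)$ gives \eqref{eq:count}.

By Lemma~\ref{lem:regular}(1) and \eqref{eq:count}, the Poincar\'e series satisfy $\mathcal P(R_H)\le\mathcal P(S_H)/(1-\beta_0)$ coefficientwise. Equality holds exactly when every layer is all of $S_H/I_{n(\mu)}$. On the other hand, lifts of a basis of $R_H$ generate $S_H[\beta_0,\beta_1,\dots]$ over $\F[r_1,r_2,\dots]$, so
\[\mathcal P(S_H)\prod_{s\ge0}(1-\beta_s)^{-1}\le\mathcal P(R_H)\prod_{s\ge1}(1-\beta_s)^{-1}.\]
This forces equality.
\end{proof}

Let $R=R_{C_2}=S[\beta_0,\beta_1,\dots]/([2]_F(\beta(x)))$. Extend the $G$-action on $S$ to $R$ by $\gamma(\beta(x))=\psi(\beta(x))$. The ring of $H$-coinvariants of $R$ is then $R_H$, so the notation is consistent.

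\begin{prop}\label{prop:Rperm}
The ring $R$ is a permutation module. The norm identifies $R_H$ with the part of $R(H)$ in degrees divisible by $e$.
\end{prop}
\begin{proof}
Let $P=S[\beta_0][\gamma^a\beta_j:0\le a<q,\ j\ge1]$, where $G/C_2$ fixes $\beta_0$ and permutes the other variables freely. Write $\psi(\beta(x))=\sum^{\gamma F}f_jx^{2^j}$. Let $A=\F[\gamma^a\eta_j:0\le a<q,\ j\ge1]$ map equivariantly to $P$ by $\eta_j\mapsto\gamma\beta_j-f_j$.

In $P_H$, the relations $\gamma^a\eta_j=0$ for $a<d-1$ eliminate the variables $\gamma^{a+1}\beta_j$. The remaining relations say that $\theta(\beta(x))=\beta(x)$. Thus $P_H\otimes_{A_H}\F=R_H$. Proposition~\ref{prop:filtration} gives $\mathcal P(P_H)=\mathcal P(A_H)\mathcal P(R_H)$, so $P_H$ is free over $A_H$.

The norm identifies $A_H$ with $A(H)$, and it makes $P(H)$ a free $P_H$-module on $1,\beta_0,\dots,\beta_0^{e-1}$. So $P(H)$ is free over $A(H)$. The reduced bar complex for $\Tor^A(P,\F)$ is, in each weight, a bounded complex of permutation modules. Its Brauer quotient at $H$ computes $\Tor^{A(H)}(P(H),\F)$. By Lemma~\ref{lem:perm}(2), $R$ is a permutation module and $R(H)=\bigoplus_{i<e}\beta_0^i\,N(R_H)$.
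\end{proof}

\section{Equivariant maps between infinite loop spaces}\label{sec:homology}

For a $B$-module $M$, write $\overline M=\pi_*^eM/2$. Let $Q(M)$ be the module of indecomposables in the underlying homology $H_*\Oz M$.

\subsection{The underlying homology}
We use two classical facts. First, $H_*(\Oz\Sigma^{2i}BP;\mathbb Z_{(2)})$ is polynomial on even generators \cite{Wi}. Second, under the circle product, $\bigoplus_iQ(\Sigma^{2i}BP)$ is generated as a nonunital $BP_*$-algebra by the images $b_j$ of the generators of $H_{2j}\CP$, $j\ge1$, and $b(x)=\sum b_jx^j$ satisfies $b(x+y)=F(b(x),b(y))$ \cite{RW}.

Let $R_+\subset R$ be the part of positive weight, and similarly for $R_H$. Formulas like the next one go back to Hunton--Turner \cite{HT} and Kashiwabara \cite{Ka}.

\begin{lem}\label{lem:underlying}
Let $M$ be a $B$-module with $\pi_*^eM$ even and torsion-free. Suppose that $\Tor^S_s(R,\overline M)$ vanishes in degree $0$ for all $s>0$. Then $H_*\Oz M$ is a polynomial algebra. Sending $\beta(x)$ to $b(x)$ gives a natural equivariant isomorphism
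\[(R_+\otimes_S\overline M)_0\cong Q(M),\]
under which weight $j$ corresponds to dimension $2j$.
\end{lem}
\begin{proof}
Let $R'=(BP_*/2)[\beta_0,\beta_1,\dots]/([2]_F(\beta(x)))$, which is the ring $R$ for the group $C_2$. Then $R=S\otimes_{BP_*}R'$, and $S$ is free over $BP_*/2$. So tensor products and Tor groups may be computed with $R'$ over $BP_*/2$.

The series $b(x)$ is a homomorphism from the additive group to $F$ in characteristic $2$. It is therefore a $2$-typical curve killed by $[2]_F$. We obtain a surjection $R'_+\to\bigoplus_iQ(\Sigma^{2i}BP)$, where the $i$th summand has degree $-i$. In weight $j$ and degree $-i$, both sides have dimension equal to the rank of $\pi_{2j-2i}BP$. For the source this is Proposition~\ref{prop:filtration}, and for the target it follows by rationalizing. So the map is an isomorphism. This proves the nonequivariant statement for wedges of even suspensions of $BP$.

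In general, choose a simplicial $BP$-module $M_\bullet$, made of such wedges, with $\pi_*M_\bullet$ a resolution of $\pi_*M$. Then $\Oz M\simeq|\Oz M_\bullet|$. Filter the simplicial algebra $H_*\Oz M_\bullet$ by powers of the augmentation ideal. The filtration is finite in each dimension, with associated graded $\operatorname{Sym}Q(M_\bullet)$. By hypothesis, $Q(M_\bullet)$ is homotopy equivalent to the constant simplicial vector space $(R_+\otimes_S\overline M)_0$. So the homology spectral sequence of the realization is concentrated in simplicial degree $0$, and $H_*\Oz M$ is polynomial with the stated indecomposables.

The isomorphism is induced by the action $B\wedge M\to M$. It is equivariant because $\gamma x=\psi(x)$ gives $\gamma(b(x))=\psi(b(x))$.
\end{proof}

\subsection{Admissible modules}
If $M$ covers $\overline M$, we regrade $\overline M(H)$ by placing dimension $k|H|$ in degree $k$. It is then a graded $S_H$-module through the norm.

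\begin{df}\label{df:adm}
A $2$-complete $B$-module $M$ is \emph{admissible} if:
\begin{enumerate}
\item $\pi_*^eM$ is even and torsion-free, and $\overline M$ is a permutation module for $G/C_2$;
\item $M$ covers $\overline M$;
\item for all $H$ and all $n,s\ge1$, the Koszul homology $H_s(w_1,\dots,w_n;\overline M(H))$ vanishes in degrees $\ge2^{n+1}-2$.
\end{enumerate}
\end{df}

\begin{prop}\label{prop:Q}
Let $M$ be admissible and put $X=\Oz M$. Then $H_*X$ is polynomial, $Q(M)$ is a permutation module covered by $B\wedge X$, and naturally
\[Q(M)(H)\cong\big((R_H)_+\otimes_{S_H}\overline M(H)\big)_0.\]
\end{prop}
\begin{proof}
The Koszul homology in Definition~\ref{df:adm} is $\Tor^{S_H}(S_H/I_n,\overline M(H))$. So Proposition~\ref{prop:filtration} shows that
\[\Tor_s^{S_H}(R_H,\overline M(H))=0\quad\text{in degrees $\ge0$, for $s>0$.}\]
The case $H=C_2$ allows us to apply Lemma~\ref{lem:underlying}.

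For a module concentrated in negative degrees, the Koszul complex on $w_1,\dots,w_n$ lies below degree $2^{n+1}-2$. So replacing $\overline M$ by $\overline M_{\ge0}$ changes none of the groups $\Tor_s$, $s\ge0$, in degree $0$. In degree $0$ and weight $j$, the reduced bar complex for $\Tor^S(R,\overline M_{\ge0})$ is a complex of permutation modules of length at most $j$. By Proposition~\ref{prop:Rperm}, its Brauer quotients compute the Tor groups above. The rest of $R(H)$ does not contribute, since its degrees are not divisible by $e$. Lemma~\ref{lem:perm}(2) now shows that $Q(M)$ is a permutation module with the stated Brauer quotients.

In particular, $Q(M)(H)$ is spanned by classes $N(b_{j_1}\cdots b_{j_k})\cdot y$ with $k\ge1$ and $y\in\pi^H_{k\rho_H}M$. We realize each of them. Let $Y=(\CP)^{\wedge k}$ with complex conjugation, and put $j=\sum j_i$. The Real orientation gives a map $\Sigma^\infty Y\to\Sigma^{k\rho_2}B$. It also gives an element of $\pi^{C_2}_{j\rho_2}(B\wedge Y)$ whose homology class is the product of the generators of the groups $H_{2j_i}\CP$. The composite
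\[\Sigma^\infty N_{C_2}^HY\longrightarrow\Sigma^{k\rho_H}N_{C_2}^Hi_{C_2}^*B\longrightarrow\Sigma^{k\rho_H}B\xrightarrow{\ y\ }M\]
defines an $H$-map $N_{C_2}^HY\to X$, as all fixed point spaces of $N_{C_2}^HY$ are connected. Push the norm of our element forward along this map. The result lies in $\pi^H_{j\rho_H}(B\wedge X)$ and represents $N(b_{j_1}\cdots b_{j_k})\cdot y$.
\end{proof}

\subsection{Sections and retractions}
Keep $M$ and $X$ as above. Choose orbit representatives $x_\alpha$, with stabilizers $K_\alpha$, for any homogeneous permutation basis of $Q(M)$. By \eqref{eq:cover}, they are represented by classes
\[\xi_\alpha\in\pi^{K_\alpha}_{k_\alpha\rho_{K_\alpha}}(B\wedge X).\]
A map $f\colon X\to\Oz L$, with $L$ a $B$-module, has a $B$-linear extension $f^\sharp\colon B\wedge X\to L$. We call $f$ \emph{additive} if its underlying map is a map of H-spaces.

\begin{thm}\label{thm:maps}
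Let $L$ be a $2$-complete $B$-module.
\begin{enumerate}
\item The underlying homotopy class of an additive $G$-map $f\colon X\to\Oz L$ is determined by the underlying classes of the $f^\sharp(\xi_\alpha)$.
\item Suppose that $L$ is cofree. For any $y_\alpha\in\pi^{K_\alpha}_{k_\alpha\rho_{K_\alpha}}L$, there is an additive $G$-map $f$ with $f^\sharp(\xi_\alpha)=y_\alpha$ for all $\alpha$.
\end{enumerate}
\end{thm}
\begin{proof}
The conjugates $g\xi_\alpha$, $g\in G/K_\alpha$, give polynomial generators of $H_*X$ which $G$ permutes. The additive transfer $\operatorname{Map}_K(H,X)\to X$ and the norm of $B$ define operations
\[\pi^K_{k\rho_K}(B\wedge X_+)\longrightarrow\pi^H_{k\rho_H}(B\wedge X_+).\]
Up to sign, they take an underlying class to the Pontryagin product of its conjugates. A monomial in the generators with stabilizer $H$ is a product of such norms, applied to restrictions of the $g\xi_\alpha$. So it lifts to $\pi^H_{*\rho_H}(B\wedge X_+)$.

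Choose one lift for each orbit of nonconstant monomials, using $\xi_\alpha$ itself for the generators. This gives a $B$-linear map
\[B\wedge W\longrightarrow B\wedge X,\]
where $W$ is a wedge of spectra $G_+\wedge_HS^{k\rho_H}$. By the Atiyah--Hirzebruch spectral sequence, it is an equivalence on underlying spectra modulo $2$.

Consequently, underlying maps $\Sigma^\infty X\to L$ correspond to their values on the monomials. Likewise, maps $\Sigma^\infty X\wedge X\to L$ correspond to their values on pairs of monomials. So a map is additive exactly when it vanishes on the decomposable monomials. This proves (1).

If $L$ is also cofree, then $[-,L]^G$ inverts underlying equivalences modulo $2$. Apply this to $B\wedge W\to B\wedge X$ and to its smash product with $B$. We obtain a bijection on $B$-linear maps to $L$, that is, a bijection $[\Sigma^\infty X,L]^G\cong[W,L]^G$. Prescribe the values $y_\alpha$ on the generators and $0$ on the other summands. The resulting map lifts to $\tau_{\ge1}L$, since all fixed point spaces of $X$ are connected.
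\end{proof}

\begin{cor}\label{cor:section}
Let $M$ be admissible, and let $p\colon L\to M$ be a $B$-linear map from a cofree $2$-complete $B$-module. If $L$ covers $\overline M$, then there is an additive $G$-map $s\colon\Oz M\to\Oz L$ with $ps\simeq\mathrm{id}$ on underlying spaces.
\end{cor}
\begin{proof}
Let $V\subset\pi^e_{k|K|}M$ be the subgroup on which $K$ acts by the orientation character of $k\rho_K$. It contains the underlying class of every element of $\pi^K_{k\rho_K}M$. Since $\pi_*^eM$ is torsion-free, $V/2$ injects into $\overline M^K$. So $\pi^K_{k\rho_K}L\to V$ is surjective modulo $2$, by \eqref{eq:cover}. Its cokernel is derived $2$-complete, and therefore zero.

We can thus choose $y_\alpha$ so that $p(y_\alpha)$ and $\mathrm{id}^\sharp(\xi_\alpha)$ have the same underlying class. Now apply both parts of Theorem~\ref{thm:maps}.
\end{proof}

\begin{cor}\label{cor:retraction}
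Let $M$ and $M'$ be admissible, and let $L$ be a cofree $2$-complete $B$-module. Let $i\colon\Oz M\to\Oz M'$ and $s\colon\Oz M\to\Oz L$ be additive $G$-maps. If $i$ is injective on $Q(M)(H)$ for every $H$, then there is a $G$-map $g\colon\Oz M'\to\Oz L$ with $gi\simeq s$ on underlying spaces.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:perm}(1), the image of the chosen basis of $Q(M)$ extends to a permutation basis of $Q(M')$. Use Theorem~\ref{thm:maps}(2) for $M'$ to construct an additive $g$ with $g^\sharp(i_*\xi_\alpha)=s^\sharp(\xi_\alpha)$. Then use Theorem~\ref{thm:maps}(1) for $M$.
\end{proof}

\section{The slice spectral sequences of $\BPG\tn m$ and $Z(a,b)$}\label{sec:slice}

\subsection{Induced differentials from lower heights}

\begin{prop}\label{prop:examples}
The modules $\Sigma^{k\rho_G}\BPG\tn m$ for $k\le2^{m+1}-2$ are admissible. So are the modules $\Sigma^{2\rho_4}Z(a,b)$.
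\end{prop}
\begin{proof}
In both cases $\overline M$ has a basis of monomials, and the $H$-fixed monomials are norms of monomials in the $\gamma^a\bar t_i$. This gives conditions (1) and (2) of Definition~\ref{df:adm}. It also shows that the corresponding suspension of $B$ covers $\overline M$.

In the first case, $\overline M(H)$ is $S_H\tn m$ shifted up by $kd\le d(2^{m+1}-2)$. Higher Koszul homology occurs only for $n>dm$, so Lemma~\ref{lem:regular}(2) gives condition (3).

In the second case, $\overline M(C_4)$ is the same as for $\Sigma^{2\rho_4}\BPC\tn b$. The module $\overline M(C_2)$ is an iterated extension of $S\tn{b,b}$ shifted by $4$, and of $S\tn{i,b}$ and $S\tn{b,i}$ shifted by $2^i+3$, for $b<i\le a$. We have
\[4\le2(2^{b+1}-2),\qquad 2^i+3\le(2^{i+1}-2)+(2^{b+1}-2).\]
So each layer satisfies condition (3) by Lemma~\ref{lem:regular}(2), and hence so does the extension.
\end{proof}

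This filtration and Lemma~\ref{lem:regular}(2) also justify the claim about the height of $Z(a,b)$, since $\pi^e_*Z(a,b)$ surjects onto the polynomial ring $S\tn{a,b}$ in $a+b$ variables.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Take $k=2^{m+1}-2$, $M=\Sigma^{k\rho_G}\BPG\tn m$ and $L=\Sigma^{k\rho_G}B^\wedge_2$. Then $L$ is cofree by Carrick's theorem, and $\Oz M=\Omega^\infty M$. Corollary~\ref{cor:section} gives a $G$-map $s\colon\Omega^\infty M\to\Omega^\infty L$ whose composite with the quotient map is the identity on underlying homotopy groups. By Lemma~\ref{lem:unstable}(2), this composite is a $G$-equivalence. Precomposing $s$ with its inverse gives a section.

Applying $\Omega^{\rho_G}$ gives sections for all smaller $k$. Composing with $B^\wedge_2\to\BPG\tn{m'}$ gives sections for finite $m'$.

Suspension by $\rho_G$ only shifts the slice tower. Apply Lemma~\ref{lem:unstable}(1) to the section for $k=2$, with $V=2\rho_G-2$. This splits the map of spectral sequences of Mackey functors in stems $\ge-1$. Both spectral sequences vanish in negative stems, so the proof is complete.
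\end{proof}

\subsection{The remaining differentials for $Z(a,b)$}
Let $G=C_4$. For $i>b$, define the $C_2$-spectrum
\[L(i,b)=\Sigma^{(2^i-1)\rho_2}\big(i_{C_2}^*B/(\bar t_j,\ \gamma\bar t_{j'}:j>i,\ j'>b)\big)^\wedge_2.\]

\begin{lem}\label{lem:C2}
The $C_2$-slice spectral sequence of $L(i,b)$ is isomorphic to
\[\bigoplus_l\SliceSS(\Sigma^{l\rho_2}\BPR\tn{i+b})^{\oplus p_{i,l}}.\]
\end{lem}
\begin{proof}
Put $h=i+b$. By Lemma~\ref{lem:regular}(2), $\pi_*^eL(i,b)$ is free over $\mathbb Z_2[v_1,\dots,v_h]$. Dividing Poincar\'e series shows that it has $p_{i,l}$ generators of degree $l$. The largest such $l$ is $(2^i-1)(2^{b+1}-1)$, which is less than $2^{h+1}-1$. The generators lift to $\pi^{C_2}_{l\rho_2}$ and define a map $\bigvee\Sigma^{l\rho_2}\BPR\to L(i,b)$.

We recall the computation of \cite{HK}; see also \cite[Theorem 9.9]{HHR}. In the degrees that occur here, the $E_2$-page for $\BPR$ is
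\[\mathbb Z_2[u_{2\sigma},a_\sigma,\bar v_1,\bar v_2,\dots]/(2a_\sigma).\]
Its differentials are generated by $d_{2^{j+1}-1}(u_{2\sigma}^{2^{j-1}})=\bar v_ja_\sigma^{2^{j+1}-1}$. For $\BPR\tn h$ one keeps only the generators and differentials with $j\le h$.

The inclusion of the subring on $u_{2\sigma},a_\sigma,\bar v_1,\dots,\bar v_h$ therefore commutes with $d_r$ for $r<2^{h+1}$. So we obtain a map
\[\bigoplus E_r(\Sigma^{l\rho_2}\BPR\tn h)\longrightarrow E_r(L(i,b)),\qquad r\le2^{h+1},\]
compatible with these differentials. It is an isomorphism for $r=2$, and hence for all $r\le2^{h+1}$.

On the last of these pages, no class of filtration $\ge2^{h+1}-1$ involves any $\bar v_j$. An integer-graded class involving no $\bar v_j$ is a generator times $u_{2\sigma}^ca_\sigma^s$ with $2c+s=l$. Its filtration is $s\le l<2^{h+1}-1$. So both sides vanish in filtrations $\ge2^{h+1}-1$, and neither has further differentials.
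\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compute}]
Let $b<i\le a$. Consider the monomials that survive in $Z(i,b)$ but not in $Z(i-1,b)$. They are the multiples of $\bar t_i$ in the variables $\bar t_1,\dots,\bar t_i,\gamma\bar t_1,\dots,\gamma\bar t_b$, together with their conjugates. This gives a cofiber sequence
\[{C_4}_+\wedge_{C_2}L(i,b)\longrightarrow Z(i,b)\longrightarrow Z(i-1,b),\]
which is split on slices.

By Proposition~\ref{prop:examples}, the proof of Theorem~\ref{thm:split} applies to $\Sigma^{2\rho_4}Z(i-1,b)$. It gives a section of $\SliceSS(B^\wedge_2)\to\SliceSS(Z(i-1,b))$, and hence of $\SliceSS(Z(i,b))\to\SliceSS(Z(i-1,b))$. The resulting map of spectral sequences
\[C_2\text{-}\SliceSS(L(i,b))\oplus C_4\text{-}\SliceSS(Z(i-1,b))\longrightarrow C_4\text{-}\SliceSS(Z(i,b))\]
is an isomorphism on $E_2$, and so on every page. Lemma~\ref{lem:C2} and induction on $i$ give the decomposition.

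The bounds for $b=2$ follow from \cite[Theorem 1.2]{HSWX} and the end of the proof of Lemma~\ref{lem:C2}. Finally, $B^\wedge_2\to Z(a,b)$ factors through $\BPC\tn m$ for $m\ge a$. So the section for $Z(a,b)$ proves the last assertion.
\end{proof}

\section{Lubin--Tate theories}\label{sec:LT}

\subsection{The coefficient ring}
Let $\kappa$ be a finite field of characteristic $2$. By \cite[Theorems 1.5 and 1.7]{BHSZ}, $E_{qm}$ is a cofree commutative $G$-ring with
\[\pi_*^eE_{qm}=W(\kappa)[\gamma^at_i,\ \gamma^au^{\pm1}:0\le a<q,\ 1\le i<m]^\wedge_{\mathfrak m}.\]
Here $|u|=2$, the action is $W(\kappa)$-linear with $\gamma^qu=-u$, and $\mathfrak m$ is generated by the conjugates of $t_1,\dots,t_{m-1}$ and of $u-\gamma u$. There is an equivariant homotopy ring map $B\to E_{qm}$. It sends $t_i$ to $t_i$ for $i<m$, to $u^{2^m-1}$ for $i=m$, and to $0$ for $i>m$. By Hahn--Shi \cite{HS}, the restriction $\pi^{C_2}_{k\rho_2}E_{qm}\to\pi^e_{2k}E_{qm}$ is an isomorphism. The norm of the lift of $u$ gives the $\rho_G$-periodicity.

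\begin{lem}\label{lem:LT}
The module $E_{qm}$ is admissible. Put $T=\overline{E_{qm}}$ and $d=[G:H]$.
\begin{enumerate}
\item The ring $T(H)$ is flat over $S_H\tn m$, and $T(H)/I_n=0$ exactly when $n\ge dm$. All higher Koszul homology of $w_1,\dots,w_n$ on $T(H)$ vanishes.
\item The $S_H$-module $T(H)$ is generated by the images of the groups $\pi^G_{k\rho_G}E_{qm}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U=\kappa[\gamma^at_i,\gamma^au^{\pm1}]$ be the uncompleted ring, and let $\Lambda=U_0^G$. The maximal ideal of $U_0$ defined by $\mathfrak m$ is $G$-invariant. So it is the only prime over its contraction to $\Lambda$, and $T=U\otimes_\Lambda\widehat\Lambda$.

Flat base change commutes with kernels and images of elements of $\F[G]$. It follows that $T$ has no new types of cyclic summands, so it is a permutation module. It also follows that $T(H)=U(H)\otimes_\Lambda\widehat\Lambda$. Since $\kappa$ is perfect, the norm identifies $U_H$ with $U(H)$. So $T(H)$ is the completion of $U_H$ at $\mathfrak m$, and the norm $T\to T(H)$ is surjective. By the theorem of Hahn--Shi, $E_{qm}$ therefore covers $T$.

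The ring $U_H$ is a localization of a free $S_H\tn m$-module, so $T(H)$ is flat. The unit $t_m$ is nilpotent modulo $I_{dm}$ by Lemma~\ref{lem:regular}(2), so $I_{dm}$ generates the unit ideal. Modulo $\mathfrak m$ and $u-1$, every $T_a$ is $x+x^{2^m}$. As $d$ is a power of two, this gives $\Theta=x+x^{2^{dm}}$. Thus $I_n$ is proper for $n<dm$. Flatness and Lemma~\ref{lem:regular}(2) give the Koszul vanishing for $n\le dm$, and it is automatic for larger $n$. This proves (1) and admissibility.

Let $\Sigma\subset T(H)$ be the submodule in (2). It is a subring. By \eqref{eq:cover}, it contains the image of $\widehat\Lambda$ and the elements $(\prod_{a<d}\gamma^au)^{\pm1}$. Hence each $\gamma^at_m$ is a unit of $\Sigma$. The ring $\Sigma_0$ is finite over $\widehat\Lambda$ and contained in the local ring $T(H)_0$, so it is complete local.

The element $\gamma^au/u$ is the unique $(2^m-1)$st root of $\gamma^at_m/t_m$ congruent to $1$. By Hensel's lemma it lies in $\Sigma_0$. So $u^d$ and $u^{2^m-1}$ are units of $\Sigma$. Their exponents are coprime, so $u$ is a unit of $\Sigma$. Thus $\Sigma$ contains $U_H$ and the image of $\widehat\Lambda$, and it equals $T(H)$.
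\end{proof}

\subsection{Comparing heights}
To compare two heights, we map one free module to both theories. One map will be surjective, and the other will be as injective as the heights allow.

\begin{proof}[Proof of Theorem~\ref{thm:LT}]
Let $M$ be $\BPG\tn m$ or $E_{qm}$. Put $M'=E_{qm'}$ and $T'=\overline{M'}$.

\smallskip
\emph{Step 1: a free module.} Choose at most continuum many classes $x_\alpha\in\pi^G_{k_\alpha\rho_G}M$ which generate every $\overline M(H)$ over $S_H$. For $\BPG\tn m$ take only the unit, and for $E_{qm}$ use Lemma~\ref{lem:LT}(2). Let
\[L=F\Big(EG_+,\bigvee_\alpha\Sigma^{k_\alpha\rho_G}B\Big)^\wedge_2.\]
In the first case $L=B^\wedge_2$, and in the second case $M$ is cofree. So in both cases the $x_\alpha$ define a $B$-linear map $p\colon L\to M$. The module $L$ is admissible, because $\overline L(H)$ is free over $S_H$ on the wedge summands, and it covers $\overline M$. Corollary~\ref{cor:section} gives an additive $G$-map $s\colon\Oz M\to\Oz L$ with $ps\simeq\mathrm{id}$ on underlying spaces.

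\smallskip
\emph{Step 2: a map $p'\colon L\to M'$.} For each of the finitely many pairs $(H,n)$ with $0\le n<dm$, put
\[D=S_H\tn{m'}/I_n,\qquad D'=T'(H)/I_n.\]
By Lemma~\ref{lem:regular}(3), $D$ is a countable domain. By Lemma~\ref{lem:LT}(1), $D'$ is a nonzero torsion-free $D$-algebra. Consider the $G$-invariant elements
\[\nu=\prod_{a<q}\gamma^au,\qquad z=\prod_{a<q}\gamma^a(t_mu^{1-2^m})\]
of $T'$. Since $m<m'$, the element $z$ lies in the maximal ideal of $T'_0$. Its image in $D'$ is a unit times $\prod_{a<d}\gamma^at_m$. This product is nonzero in $D$. Indeed, it equals $1$ at the point where every $T_a=x+x^{2^m}$, and $I_n$ vanishes at that point. So $z$ is not nilpotent in $D'$, and $f\mapsto f(z)$ embeds $\F[\![Z]\!]$ in $D'$.

By transfinite induction, choose $f_\alpha\in\F[\![Z]\!]$ so that the elements $\nu^{k_\alpha}f_\alpha(z)$ are linearly independent over $D$ in $D'$, for all pairs $(H,n)$ at once. This is possible because fewer than continuum many elements span a space of cardinality less than the continuum over the countable field $\operatorname{Frac}D$. By \eqref{eq:cover}, the chosen elements lift to $\pi^G_{k_\alpha\rho_G}M'$. They define a $B$-linear map $p'\colon L\to M'$.

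\smallskip
\emph{Step 3: on $Q(L)(H)$, the kernel of $p'$ lies in the kernel of $p$.} Let
\[L'=\overline L(H)\otimes_{S_H}S_H\tn{m'}.\]
Both $\overline L(H)\to\overline M(H)$ and $\overline L(H)\to T'(H)$ factor through $L'$. The kernel of $L'/I_n\to T'(H)/I_n$ is zero for $n<dm$, by Step 2. For $n\ge dm$ it is killed by $I_{dm}$.

Tensor the filtration of Proposition~\ref{prop:filtration} with $L'\to T'(H)$. On the side of $T'(H)$ the resulting sequences remain short exact, by Lemma~\ref{lem:LT}(1). The snake lemma and induction along the filtration then show that, in each weight, the kernel of
\[R_H\otimes_{S_H}L'\longrightarrow R_H\otimes_{S_H}T'(H)\]
is killed by a power of $I_{dm}$.

By Proposition~\ref{prop:Q}, it remains to see that no nonzero element of degree $0$ in $R_H\otimes_{S_H}\overline M(H)$ is killed by a power of $I_{dm}$. For $M=E_{qm}$ this holds because $I_{dm}$ generates the unit ideal.

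For $M=\BPG\tn m$, admissibility shows that the filtration of $R_H$ remains a filtration after tensoring with $\overline M(H)$, in degrees $\ge0$. Its layers are copies of $S_H\tn m/I_n$ shifted down by at least $2^{n+1}-2$. By Lemma~\ref{lem:regular}(2), the layers with $n\ge dm$ vanish in degrees $\ge0$, and $w_{dm}$ acts injectively on the others. So $w_{dm}$ acts injectively in degrees $\ge0$, as required.

\smallskip
\emph{Step 4: the retraction.} Put $i=p's\colon\Oz M\to\Oz M'$. Since $ps$ is the identity on $Q(M)$, Step 3 shows that $i$ is injective on every $Q(M)(H)$. Corollary~\ref{cor:retraction} gives $g$ with $gi\simeq s$ on underlying spaces. So $pgi$ is a $G$-self-map of $\Oz M$ whose underlying map is homotopic to the identity.

This map is a $G$-equivalence. For $\BPG\tn m$ this is Lemma~\ref{lem:unstable}(2). For $E_{qm}$ it holds because each fixed point space of $\Oz E_{qm}$ is the base component of the homotopy fixed points. Hence $\Oz M$ is a retract of $\Oz M'$.

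Passing to $\tau_{\ge1}$ does not change the spectral sequences in the stems named in (1) and (2). So these statements follow from Lemma~\ref{lem:unstable}(1). For (3), use $\rho_G$-periodicity to replace $V$ by an actual representation with a nonzero fixed vector, and apply $\pi_V^G$ to the retraction.
\end{proof}

\begin{thebibliography}{HSWX}
\bibitem[BHSZ]{BHSZ} A. Beaudry, M. A. Hill, X. D. Shi, M. Zeng, \emph{Models of Lubin--Tate spectra via Real bordism theory}, Adv. Math. 392 (2021).
\bibitem[BJW]{BJW} J. M. Boardman, D. C. Johnson, W. S. Wilson, \emph{Unstable operations in generalized cohomology}, Handbook of Algebraic Topology, 1995.
\bibitem[Bo]{Bo} S. Bouc, \emph{R\'esolutions de foncteurs de Mackey}, Proc. Sympos. Pure Math. 63 (1998).
\bibitem[Ca]{Ca} C. Carrick, \emph{Cofreeness in Real bordism theory and the Segal conjecture}, Proc. Amer. Math. Soc. 150 (2022).
\bibitem[CH]{CH} C. Carrick, M. A. Hill, \emph{On higher real $K$-theories and finite spectra}, arXiv:2507.07051.
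\bibitem[CM]{CM} S. G. Chadwick, M. A. Mandell, \emph{$E_n$ genera}, Geom. Topol. 19 (2015).
\bibitem[DHL+]{DHL} Z. Duan, M. A. Hill, G. Li, Y. Liu, X. D. Shi, G. Wang, Z. Xu, \emph{Periodicity and finite complexity in higher real $K$-theories}, arXiv:2512.01161.
\bibitem[DLS]{DLS} Z. Duan, G. Li, X. D. Shi, \emph{Vanishing lines in chromatic homotopy theory}, arXiv:2204.08600.
\bibitem[HS]{HS} J. Hahn, X. D. Shi, \emph{Real orientations of Lubin--Tate spectra}, Invent. Math. 221 (2020).
\bibitem[HH]{HH} M. A. Hill, M. J. Hopkins, \emph{Real Wilson spaces I}, arXiv:1806.11033.
\bibitem[HHR]{HHR} M. A. Hill, M. J. Hopkins, D. C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016).
\bibitem[HHR2]{HHR2} M. A. Hill, M. J. Hopkins, D. C. Ravenel, \emph{The slice spectral sequence for the $C_4$ analog of real $K$-theory}, Forum Math. 29 (2017).
\bibitem[HSWX]{HSWX} M. A. Hill, X. D. Shi, G. Wang, Z. Xu, \emph{The slice spectral sequence of a $C_4$-equivariant height-4 Lubin--Tate theory}, arXiv:1811.07960.
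\bibitem[HY]{HY} M. A. Hill, C. Yarnall, \emph{A new formulation of the equivariant slice filtration with applications to $C_p$-slices}, Proc. Amer. Math. Soc. 146 (2018).
\bibitem[HK]{HK} P. Hu, I. Kriz, \emph{Real-oriented homotopy theory and an analogue of the Adams--Novikov spectral sequence}, Topology 40 (2001).
\bibitem[HT]{HT} J. R. Hunton, P. R. Turner, \emph{Coalgebraic algebra}, J. Pure Appl. Algebra 129 (1998).
\bibitem[Ka]{Ka} T. Kashiwabara, \emph{Homological algebra for coalgebraic modules and mod $p$ $K$-theory of infinite loop spaces}, $K$-Theory 21 (2000).
\bibitem[KW]{KW} N. Kitchloo, W. S. Wilson, \emph{Unstable splittings for real spectra}, Algebr. Geom. Topol. 13 (2013).
\bibitem[MSZ]{MSZ} L. Meier, X. D. Shi, M. Zeng, \emph{Transchromatic phenomena in the equivariant slice spectral sequence}, arXiv:2403.00741.
\bibitem[RW]{RW} D. C. Ravenel, W. S. Wilson, \emph{The Hopf ring for complex cobordism}, J. Pure Appl. Algebra 9 (1977).
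\bibitem[Wi]{Wi} W. S. Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson cohomology}, I, Comment. Math. Helv. 48 (1973); II, Amer. J. Math. 97 (1975).
\bibitem[Wu]{Wu} Y. Wu, \emph{Burklund--Lin--Wang--Xu methods in the cofiber-of-tau formalism and applications to equivariant slice differentials}, arXiv:2606.02779.
\end{thebibliography}

\end{document}
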